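\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{fact}[theo]{Fact}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\T{{\mathbb T}}
\def\K{{\mathcal K}}
\def\cC{{\mathcal C}}
\def\eps{\varepsilon}

\title{\bf Limit and critical behavior of the percolation of averages on the complete graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We study the longest path of average weight at most $\lambda$ in the complete graph on $n$ vertices with independent exponential weights. We prove that its length divided by $n$ converges to the limit which Aldous predicted by the cavity method. We then find the exact asymptotics of this limit, constant included, at the critical point $1/e$. We also determine the length up to logarithmic factors throughout the critical window. Near the critical point the weights form a branching potential close to the boundary case, which we confine by barriers.

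\section{Introduction}

Give each edge $e$ of the complete graph $K_n$ an independent exponential weight $w_e$ of mean $n$. All paths are self-avoiding. For a path $\gamma$, let $|\gamma|$ be its number of edges and $w(\gamma)$ its total weight. The problem of \emph{percolation of averages} is to describe
\[
L_n(\lambda):=\max\{|\gamma|:\ w(\gamma)\le\lambda|\gamma|\},\qquad \lambda>0 .
\]
Seen from a vertex, $K_n$ converges to the Poisson weighted infinite tree $\T$, with root $o$. In this tree the weights of the edges from each vertex to its children form an independent Poisson process of rate $1$ on $(0,\infty)$. Given a \emph{price} $\mu>0$, we call $g_e:=1-w_e/\mu$ the \emph{gain} of $e$. For $z\in\T$, let $V(z)$ be minus the total gain of the path from $o$ to $z$. Then $V$ is a branching random walk, and
\[
\psi(t):=\log\E\Big[\sum_{|z|=1}e^{-tV(z)}\Big]=\log\frac{\mu e^t}{t},\qquad \psi(1)=\log(e\mu),\qquad \psi'(1)=0 .
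\]
So $\mu=1/e$ is the boundary case in the sense of Biggins and Kyprianou \cite{BK}. We write $\eps:=e\lambda-1$.

D.~Aldous \cite{A98} showed that $L_n(\lambda)$ is of order $\log n$ if $\eps<0$ and of order $n$ if $\eps>0$. In \cite{A05} he used the non-rigorous cavity method to predict the limit of $L_n(\lambda)/n$. Numerical work led him to expect that it vanishes like $\eps^3$. J.~Ding and S.~Goswami \cite{DG} disproved this exponent: for small fixed $\eps>0$, with high probability,
\begin{equation}\label{DG}
e^{-C/\sqrt\eps}\le L_n(\lambda)/n\le e^{-c/\sqrt\eps}
\end{equation}
for two absolute constants $c$ and $C$. When $\eps$ depends on $n$, J.~Ding \cite{D} proved that $L_n(\lambda)$ is of order $(\log n)^3$ for $|\eps|\le c(\log n)^{-2}$ and at least a power of $n$ for $\eps\ge C(\log n)^{-2}$. A second transition therefore takes place between these two values. Two neighboring problems are better understood. J.~W\"astlund \cite{W} solved the traveling salesman problem, in which every vertex is visited. J.~Ding, N.~Sun and D.~Wilson \cite{DSW} showed that the minimum mean weight of a cycle, when it exceeds $1/e$, corresponds to $\eps\sim\pi^2/(2\log^2 n)$.

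To our knowledge three questions remained open: whether the cavity prediction is correct, what the true behavior in \eqref{DG} is, and where the second transition lies. We answer all three.

Our barrier estimates are in the spirit of the work of P.~Andreoletti and X.~Chen \cite{AC} on the range of a random walk in a boundary case potential. They keep only the sites along which the potential never falls far below its running maximum, a barrier due to Y.~Hu and Z.~Shi \cite{HS}. Behind the barrier, a second moment bound shows that the count is close to its conditional mean. That mean is an additive functional of the potential, governed in the limit by the derivative martingale. We use a barrier and a second moment bound for paths in $K_n$ in the proof of Theorem \ref{window}.

\subsection{Results on the length}

The first theorem replaces \eqref{DG} by an equivalent.

\begin{theo}\label{main}
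For every $\lambda>1/e$, $L_n(\lambda)/n$ converges in probability to a constant $\delta(\lambda)\in(0,1]$. As $\eps=e\lambda-1\downarrow0$,
\begin{equation}\label{equiv}
\delta(\lambda)\sim\frac{\pi}{4}\,e^{2c_*+2/3}\,(2\eps)^{-3/2}\exp\Big(-\frac{\pi}{\sqrt{2\eps}}\Big).
\end{equation}
\end{theo}

The function $\delta$ is identified in Theorem \ref{cavity}. The constant $c_*$ is defined by the next lemma.

\begin{lem}\label{wave}
There is exactly one $C^1$ function $\Lambda_*:\mathbb R\to[0,\infty)$ such that
\begin{equation}\label{waveq}
\Lambda_*'(x+1)=-e^{-1}\big(1-e^{-\Lambda_*(x)}\big),\qquad x\in\mathbb R,
\end{equation}
and such that $e^x\Lambda_*(x)-x$ has a finite limit $c_*$ as $x\to+\infty$.
\end{lem}

In probabilistic terms, $e^{-\Lambda_*(x)}=\E[\exp(-e^{-x}D_\infty)]$, where $D_\infty$ is the limit of the derivative martingale of $V$ at $\mu=1/e$. We do not use this representation. Statements like Lemma \ref{wave} are known for general branching random walks \cite{BK,BIM}, and we include a direct proof.

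We next let $\eps$ tend to $0$ with $n$, at any speed.

\begin{theo}\label{window}
Let $\lambda_n=(1+\eps_n)/e$, with $\eps_n>0$ and $\eps_n\to0$. With probability tending to $1$,
\[
\Big|\log L_n(\lambda_n)-\Big(\log n-\frac{\pi}{\sqrt{2\eps_n}}\Big)_+\Big|\le12\log\log n .
\]
\end{theo}

For $\eps_n=t(\log n)^{-2}$, the length is thus at most a power of $\log n$ if $t\le\pi^2/2$, and it is $n^{1-\pi/\sqrt{2t}+o(1)}$ if $t>\pi^2/2$. This locates the second transition of \cite{D}.

\subsection{A cavity point of view}

Let $(g_i)$ be a Poisson process of rate $\mu$ on $(-\infty,1]$. Let $(X_i)$ be independent copies of a real random variable $X$ with $\E[X_+]<\infty$, independent of $(g_i)$. Order the points $g_i+X_i$ as $Y_1>Y_2>\cdots$. We say that $X$ is a \emph{solution at price $\mu$} if
\begin{equation}\label{RDE}
X\overset{d}{=}\min(Y_1,-Y_2).
\end{equation}
This is the cavity equation of \cite{A05}, rescaled and written with a single unknown.

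\begin{prop}\label{exist}
For every $\mu>1/e$ there is a solution. Every solution satisfies $\E[e^{c|X|}]<\infty$ for some $c>0$.
\end{prop}

With $X'$ an independent copy of a solution $X$, set
\begin{equation}\label{dw}
d_\mu:=\frac\mu2\,\E\big[(1+X+X')_+\big],\qquad
\omega_\mu:=\frac{\mu^2}4\,\E\big[(1+X+X')_+^2\big],\qquad
F(\mu):=\mu d_\mu-\omega_\mu .
\end{equation}
We do not claim that the solution is unique. Every statement below holds for any choice of solutions.

\begin{theo}\label{cavity}
The number $F(\mu)$ does not depend on the solution. For every $\lambda>1/e$,
\begin{equation}\label{delta}
\frac{L_n(\lambda)}n\ \longrightarrow\ \delta(\lambda):=\inf_{\mu>\lambda}\frac{F(\mu)}{\mu-\lambda}>0\qquad\text{in probability.}
\end{equation}
Moreover $\omega_\mu/d_\mu>1/e$ and $\delta(\omega_\mu/d_\mu)=d_\mu$ for every $\mu>1/e$.
\end{theo}

The last identity is the parametric form in which the limit was predicted.

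\subsection{Ideas of the proofs and organization}

For $\mu$ slightly larger than $1/e$, define a small $b>0$, and then $a$ and $s$, by
\begin{equation}\label{abs}
\mu=\frac b{\sin b}\,e^{-b\cot b},\qquad a:=b\cot b,\qquad s:=a+ib=\frac b{\sin b}\,e^{ib}.
\end{equation}
Then $\mu e^s=s$, that is, $s$ is a complex zero of $\psi$. Taylor expansion gives
\begin{equation}\label{taylor}
a=1-\frac{b^2}3+O(b^4),\qquad \log(e\mu)=\frac{b^2}2+O(b^4),\qquad \frac\pi b=\frac{\pi}{\sqrt{2(e\mu-1)}}+O(b).
\end{equation}

\noindent{\bf Theorem \ref{window}.} The barrier is placed at distance about $\pi/b$. Along a path of large gain the potential often lies that far below its running maximum. A first moment bound shows that only $O(ne^{-\pi/b})$ vertices allow it to reach a new minimum there. Conversely, we grow a population of paths behind the barrier. A weighted count of this population has a small conditional second moment, so it follows its conditional mean.

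\smallskip
\noindent{\bf Theorem \ref{cavity}.} A solution of \eqref{RDE} yields a family of doubly infinite paths in $\T$, together with a certificate of optimality. We transfer both to $K_n$ by taking conditional means given the weights. This makes the family of paths fractional, and we round it with Edmonds' theorem on matchings.

\smallskip
\noindent{\bf Theorem \ref{main}.} The mean number $\Lambda(x)$ of points $Y_i$ above $x$ solves a delay equation. It equals $1$ at some point $-A$, and the barrier estimate forces $A\to\infty$. Between $-A$ and $A$ the equation is almost linear, and $e^{ax}\Lambda(x)$ is one arch of a sinusoid. The wave $\Lambda_*$ gives its amplitude and a conservation law gives its phase. Matching a wave with a sinusoid is the heuristic of Brunet and Derrida \cite{BD}.

\smallskip
\emph{In Section \ref{s2}} we deduce the theorems from five propositions. \emph{In Section \ref{s3}} we study \eqref{RDE} near the boundary case. \emph{In Section \ref{s4}} we prove the propositions about $K_n$. The \emph{Appendix} proves Proposition \ref{exist} and the uniqueness in Lemma \ref{wave}. The letters $c,C$ denote positive constants whose values may vary, and w.h.p.\ means with probability tending to $1$ as $n\to\infty$.

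\section{Proof of the theorems}\label{s2}

Let $G_n(\mu):=\max_\gamma\sum_{e\in\gamma}g_e$ be the largest gain of a path at price $\mu$. A path of average weight at most $\lambda$ gains at least $1-\lambda/\mu$ per edge, so
\begin{equation}\label{LG}
(\mu-\lambda)L_n(\lambda)\le\mu\,G_n(\mu),\qquad \mu>\lambda .
\end{equation}

\subsection{Barrier estimates: proof of Theorem \ref{window}}

The following two bounds are proved in Section \ref{s41}. Put $\Theta_n:=n\exp(-\pi/\sqrt{2\eps_n})$.

\begin{prop}\label{up}
There is a constant $C$ such that $\E[G_n(\mu)]\le\pi/b+Cne^{-\pi/b}$ for all $n$ and all $b\le1/2$.
\end{prop}

\begin{prop}\label{low}
If $\eps_n\to0$ and $\Theta_n\ge(\log n)^{12}$, then w.h.p.\ $L_n(\lambda_n)\ge\Theta_n(\log n)^{-11}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{window}]
The lower bound follows from Proposition \ref{low} for those $n$ with $\Theta_n\ge(\log n)^{12}$. For the others it suffices that $L_n(\lambda_n)\ge1$ w.h.p.

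For the upper bound, monotonicity lets us assume $\eps_n\ge(\log n)^{-2}$, since $\Theta_n\le1$ at this value. Take $\mu=\lambda_n(1+\eps_n^{3/2})$. By \eqref{taylor}, $\pi/b=\pi/\sqrt{2\eps_n}+O(1)$. So \eqref{LG} and Proposition \ref{up} give
\[
\E[L_n(\lambda_n)]\le C\eps_n^{-2}+C\eps_n^{-3/2}\Theta_n\le C(\log n)^4\max(1,\Theta_n),
\]
and we conclude by Markov's inequality.
\end{proof}

\subsection{Convergence of $L_n(\lambda)/n$: proof of Theorem \ref{cavity}}

Consider a random decoration of the weighted tree $\T$, for instance a subgraph. It is called \emph{invariant} if the $\sigma$-finite measure
\[
\vec\P(\cdot):=\E\Big[\sum_{u\sim o}{\bf 1}\{(\text{decorated tree},o,u)\in\cdot\}\Big]
\]
on isomorphism classes is preserved by exchanging $o$ and $u$. This is involution invariance, see \cite{A01,AL}. Let $\K$ be the set of finite pairs
\[
(d,\omega)=\Big(\P(o\text{ has degree $2$ in }\cC),\ \frac12\E\Big[\sum_{e\ni o,\ e\in\cC}w_e\Big]\Big),
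\]
where $\cC$ runs over the invariant subgraphs with all degrees in $\{0,2\}$. The set $\K$ contains $(0,0)$. It is convex, because mixtures of invariant subgraphs are invariant. The next two propositions are proved in Sections \ref{s43} and \ref{s44}.

\begin{prop}\label{dual}
For any solution at price $\mu>1/e$, we have $(d_\mu,\omega_\mu)\in\K$. For every $\eta>0$, w.h.p.\ $\mu G_n(\mu)\le(\mu d_\mu-\omega_\mu+\eta)n$.
\end{prop}

\begin{prop}\label{primal}
Let $(d,\omega)\in\K$ and $\eta>0$. W.h.p.\ $K_n$ contains a path $\gamma$ with $|\gamma|\ge(d-\eta)n$ and $w(\gamma)\le(\omega+\eta)n$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{cavity}]
Together, the two propositions show that for any solution
\begin{equation}\label{Fmax}
\frac{\mu G_n(\mu)}n\ \longrightarrow\ \mu d_\mu-\omega_\mu=\max_{(d,\omega)\in\K}(\mu d-\omega)\qquad\text{in probability.}
\end{equation}
Hence $F$ is well defined, nonnegative and convex on $(1/e,\infty)$, and $d_\mu$ is a subgradient of $F$ at $\mu$. Since $d_\mu>0$ for every $\mu$ (Lemma \ref{basic} below), $F$ is positive. Proposition \ref{up} and Fatou's lemma give
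\begin{equation}\label{Fsmall}
F(\mu)\le Ce^{-\pi/b}=o(\mu-1/e)\qquad\text{as }\mu\downarrow1/e .
\end{equation}

The upper bound in \eqref{delta} follows from \eqref{LG} and \eqref{Fmax}. For the lower bound, let
\[
\delta^*:=\sup\{d:\ (d,\omega)\in\K,\ \omega<\lambda d\}.
\]
As $F(\lambda)>0$, this set is not empty and $\delta^*>0$. By Proposition \ref{primal}, for every $\eta>0$, w.h.p.\ $L_n(\lambda)\ge(\delta^*-\eta)n$. It remains to check that $\delta(\lambda)\le\delta^*$.

The convex set $\{(d-\delta^*,\lambda d-\omega):(d,\omega)\in\K\}$ does not meet the open positive quadrant. So there are $p,t\ge0$, not both zero, such that
\[
p(d-\delta^*)+t(\lambda d-\omega)\le0\qquad\text{on }\K .
\]
Here $p>0$, because $F(\lambda)>0$. If $t>0$, the price $\mu=\lambda+p/t$ satisfies $F(\mu)\le(\mu-\lambda)\delta^*$. If $t=0$, then $F(\mu)\le\mu\delta^*$ for all $\mu$, and we let $\mu\to\infty$. This proves \eqref{delta}.

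Finally let $\lambda=\omega_\mu/d_\mu$. By \eqref{Fmax}, $F(\mu')\ge(\mu'-\lambda)d_\mu$ for all $\mu'>1/e$, with equality at $\mu'=\mu$. Thus $\lambda>1/e$ by \eqref{Fsmall}, $\lambda<\mu$ since $F(\mu)>0$, and $\delta(\lambda)=d_\mu$.
\end{proof}

\subsection{Behavior at the critical point: proof of Theorem \ref{main}}

Section \ref{s3} is devoted to the following statement.

\begin{prop}\label{dens}
As $\mu\downarrow1/e$, we have $d_\mu\sim\frac\pi4e^{2c_*-1/3}\,b^{-3}e^{-\pi/b}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Only \eqref{equiv} is left to prove. By \eqref{abs}, $db/d\mu\sim e/b$, so the derivative of $-\pi/b$ with respect to $\mu$ is equivalent to $e\pi b^{-3}$. Since $F$ is the integral of its subgradient and vanishes at $1/e$,
\[
F(\mu)\sim K e^{-\pi/b},\qquad K:=\tfrac14e^{2c_*-4/3}.
\]
Now let $b$ correspond to the price $\lambda$, and write $\mu=\lambda+tb^3/(e\pi)$. Uniformly in $t\in(0,2]$,
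\[
\frac{F(\mu)}{\mu-\lambda}\sim e\pi K\,b^{-3}e^{-\pi/b}\,\frac{e^t}t .
\]
The sublevel sets of the left side are intervals, because $F$ is convex. For small $b$ its value at $t=2$ exceeds its value at $t=1$, so the infimum may be restricted to $t\le2$. As $\min_{t>0}e^t/t=e$, we get $\delta(\lambda)\sim e^2\pi Kb^{-3}e^{-\pi/b}$. By \eqref{taylor}, this is \eqref{equiv}.
\end{proof}

\section{The cavity equation near the boundary case}\label{s3}

\subsection{A delay equation and its conservation law}

Put
\[
T(x):=\P(X>x),\qquad \Lambda(x):=\mu\int_{x-1}^\infty T(y)\,dy,\qquad q(x):=T(x)T(-1-x).
\]
The $Y_i$ form a Poisson process, and $\Lambda(x)$ is its mean number of points above $x$. The function $\Lambda$ is nonincreasing and $\mu$-Lipschitz. Computing $\P(Y_1>x,\,Y_2<-x)$, we see that \eqref{RDE} is equivalent to
\begin{equation}\label{Teq}
T(x)=\Lambda(x)e^{-\Lambda(-x)},\qquad T(-x)=(1+\Lambda(x))e^{-\Lambda(x)}-e^{-\Lambda(-x)},\qquad x\ge0 .
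\end{equation}
In particular $T$ is continuous and $\Lambda'(x+1)=-\mu T(x)$. For all real $x$,
\begin{equation}\label{Tbd}
\Lambda(x)e^{-\Lambda(-|x|)}\le T(x)\le1-e^{-\Lambda(x)} .
\end{equation}
The left side is the probability that exactly one point lies above $-|x|$ and that it lies above $x$. The right side is $\P(Y_1>x)$.

\begin{lem}\label{basic}
Every solution has the following properties.
\begin{enumerate}
\item[(i)] $\Lambda(x+\frac12)\ge\frac\mu2e^{-\Lambda(-|x|)}\Lambda(x)$ for all $x$. In particular $\Lambda>0$.
\item[(ii)] Suppose that $\Lambda(-|x|)\le\eta$ for $x\in[x_1,x_2]$. Let $\theta_0=0$ and $\theta_{k+1}=\mu e^{-\eta}e^{\theta_k}$. Then $-\Lambda'/\Lambda\ge\theta_k$ on $[x_1+k,x_2]$.
\item[(iii)] We have
\begin{equation}\label{cons}
2-2(1+\Lambda(0))e^{-\Lambda(0)}=\mu\int_{-1}^0q(x)\,dx ,
\end{equation}
\begin{equation}\label{dq}
d_\mu=\mu\int_{-1/2}^\infty q(x)\,dx\ \ge\ 1-(1+\Lambda(0))e^{-\Lambda(0)}>0 .
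\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from $\Lambda(x+\frac12)\ge\frac\mu2T(x)$ and \eqref{Tbd}. Positivity propagates from large negative $x$. Part (ii) follows by induction from
\[
-\frac{\Lambda'(x+1)}{\Lambda(x+1)}\ge\mu e^{-\eta}\frac{\Lambda(x)}{\Lambda(x+1)},\qquad x\in[x_1,x_2].
\]
(Both arguments are classical in the oscillation theory of delay equations, see \cite{GL}.)

For (iii), let $W(x):=2-(2+\Lambda(x))e^{-\Lambda(x)}-\Lambda(x)e^{-\Lambda(-x)}$ for $x\ge0$. By \eqref{Teq},
\[
W'(x)=\Lambda'(x)T(-x)-\Lambda'(-x)T(x)=\mu\big(q(x)-q(x-1)\big).
\]
So $W(x)-\mu\int_{x-1}^xq$ is constant. It tends to $0$ at infinity, and its value at $x=0$ gives \eqref{cons}. Next,
\[
(1+X+X')_+=\int{\bf 1}\{X>x,\ X'>-1-x\}\,dx ,
\]
so $d_\mu=\frac\mu2\int q$. As $q$ is symmetric about $-1/2$, \eqref{dq} follows from \eqref{cons}.
\end{proof}

\subsection{Linearization}

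In the rest of Section \ref{s3}, $\mu\downarrow1/e$, and the constants depend neither on $\mu$ nor on the solution.

By convexity $d_\mu\le F(2\mu-1/e)/(\mu-1/e)$, which tends to $0$ by \eqref{Fsmall}. So $\Lambda(0)\to0$ by \eqref{dq}. Lemma \ref{basic}(i) and the Lipschitz bound then give $\Lambda(-R)\to0$ for every fixed $R$. Define $A$ by $\Lambda(-A)=1$. We have just shown that $A\to\infty$.

Lemma \ref{basic}(ii) with $\eta=1$ gives $-\Lambda'/\Lambda\ge e^{-2}$ on $[-A+1,0]$. So for each $\eta>0$ we have $\Lambda\le\eta$ on $[-A+C_\eta,0]$. The sequence defined by $\theta_0=0$ and $\theta_{k+1}=e^{-1-\eta}e^{\theta_k}$ converges to the smallest root of $\theta e^{1-\theta}=e^{-\eta}$, which exceeds $3/4$ for small $\eta$. A second use of Lemma \ref{basic}(ii) yields
\begin{equation}\label{decay}
\Lambda(x)\le Ce^{-3(x+A)/4},\qquad -A\le x\le0 .
\end{equation}
Introduce
\[
v(x):=e^{a(x+A)}\Lambda(x),\qquad \nu(x):=e^{a(x+A)}\big(\Lambda(x)-T(x)\big).
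\]
By \eqref{Tbd}, $0\le\nu(x)\le v(x)\min(1,\Lambda(-|x|))$, and $\Lambda-T\ge e^{-1}$ wherever $\Lambda\ge1$. With \eqref{decay} and the Lipschitz bound, we obtain
\begin{equation}\label{nu}
\nu(x)\le Ce^{-|x+A|/2}\ \text{ for }x\le0,\qquad \nu\ge c\ \text{ on }[-A-1,-A].
\end{equation}

Since $\mu e^s=s$, the function $e^{s(x+1)}\Lambda(x+1)-s\int_x^{x+1}e^{sy}\Lambda(y)\,dy$ has derivative $se^{sx}(\Lambda-T)(x)$. It vanishes at $-\infty$. Integrating and multiplying by $e^{aA-ibx}/s$, we get
\begin{equation}\label{key}
\mathcal Lv(x):=\frac{\sin b}b\,v(x+1)-\int_0^1e^{ibt}v(x+t)\,dt=\int_{-\infty}^xe^{ib(y-x)}\nu(y)\,dy .
\end{equation}
The operator $\mathcal L$ annihilates $e^{ibx}$ and multiplies $e^{-ibx}$ by $1/s-1$. We therefore set
\[
\zeta:=\frac s{1-s}\int_{-\infty}^0e^{iby}\nu(y)\,dy,\qquad v_0(x):=\zeta e^{-ibx}+\bar\zeta e^{ibx},\qquad f:=v-v_0 .
\]
Then $\mathcal Lf(x)=\int_0^xe^{ib(y-x)}\nu(y)\,dy$ for all real $x$. We have $s/(1-s)=ib^{-1}(1+O(b))$. By \eqref{nu}, we can thus write
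\begin{equation}\label{v0}
\zeta=\frac{i\alpha}{2b}\,e^{-ib(A-\beta)},\qquad v_0(x)=\frac\alpha b\sin\big(b(x+A-\beta)\big),\qquad c\le\alpha\le C,\quad|\beta|\le C .
\end{equation}

To bound $f$, observe that
\[
\operatorname{Re}\mathcal Lf(x)-\frac1b\operatorname{Im}\mathcal Lf(x)=\frac{\sin b}bf(x+1)-\int_0^1\Big(\cos bt-\frac{\sin bt}b\Big)f(x+t)\,dt .
\]
The kernel tends to $1-t$, whose integral is $1/2$. So for small $b$,
\begin{equation}\label{contr}
|f(x+1)|\le\frac35\max_{[x,x+1]}|f|+2\,\Big|\int_0^x(1+|x-y|)\nu(y)\,dy\Big| .
\end{equation}
For $-A\le x\le0$ the last term is at most $Ce^{-(x+A)/2}$. Also $|f|\le C$ on $[-A,-A+1]$. Hence the maximum $m$ of $e^{(x+A)/4}|f(x)|$ over $[-A,1]$ satisfies $m\le\frac35e^{1/4}m+C$. As $\frac35e^{1/4}<1$,
\begin{equation}\label{err}
|v(x)-v_0(x)|\le Ce^{-(x+A)/4},\qquad -A\le x\le1 .
\end{equation}

\subsection{Shape and position of the front}

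From any sequence $\mu\downarrow1/e$, extract a subsequence along which $\alpha\to\alpha_\infty$, $\beta\to\beta_\infty$ and $\Lambda(\cdot-A)\to\Lambda_\infty$ locally uniformly. Since $\Lambda(0)\to0$, \eqref{Teq} shows that $T(\cdot-A)\to1-e^{-\Lambda_\infty}$ locally uniformly. So $\Lambda_\infty$ solves \eqref{waveq}. By \eqref{v0} and \eqref{err},
\[
e^x\Lambda_\infty(x)=\alpha_\infty(x-\beta_\infty)+O(e^{-x/4}),\qquad x\ge0 .
\]
Thus $\Lambda_\infty(\cdot+\log\alpha_\infty)$ has the properties required in Lemma \ref{wave}, with limit $\log\alpha_\infty-\beta_\infty$. This proves the existence in that lemma. The uniqueness, proved in the Appendix, implies that
\begin{equation}\label{cstar}
\log\alpha-\beta\longrightarrow c_* .
\end{equation}

We now locate $A$. Let $\tau(x):=e^{-ax}v_0(x)=\zeta e^{-sx}+\bar\zeta e^{-\bar sx}$. On $[-1,0]$ we have $|\tau|\le CA$. By \eqref{nu} and \eqref{err}, both $e^{aA}\Lambda$ and $e^{aA}T$ equal $\tau+O(e^{-A/4})$ there. The left side of \eqref{cons} is $\Lambda(0)^2+O(\Lambda(0)^3)$. Multiplying \eqref{cons} by $e^{2aA}$, we get
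\[
\mu\int_{-1}^0\tau(x)\tau(-1-x)\,dx-\tau(0)^2=O(Ae^{-A/4})=o(1).
\]
On the left, the terms in $|\zeta|^2$ cancel, because $\mu(e^s-e^{\bar s})/(s-\bar s)=1$. What remains is $2\operatorname{Re}[\zeta^2(s-1)]$. By \eqref{taylor}, $s-1=i|s-1|\,e^{i(b/3+O(b^3))}$ and $|s-1|\sim b$. Inserting \eqref{v0}, we find
\[
\sin\big(2b(A-\beta-\tfrac16)\big)=o(b).
\]
So $A-\beta=\frac16+\frac{j\pi}{2b}+o(1)$ for an integer $j$, and $j\ge1$ since $A\to\infty$.

Suppose that $j\ge2$. Then the point $x=-A+\beta+\pi/b+\frac1{10}$ lies in $[-A,0]$. At this point $v_0(x)=-\frac\alpha b\sin\frac b{10}\le-c$, while $f(x)=o(1)$ by \eqref{err}. This contradicts $v>0$. Therefore
\begin{equation}\label{A}
A=\frac\pi{2b}+\beta+\frac16+o(1).
\end{equation}

\subsection{Proof of Proposition \ref{dens}}

We first extend the estimates to the right of the origin. For $0\le y\le A$, \eqref{decay} gives $\nu(y)\le Ce^{-3(A-y)/4}v(y)$. As $\Lambda$ is nonincreasing, $v(x+1)\le e\,v(x+t)$ for $t\in[0,1]$. So the imaginary part of \eqref{key} and \eqref{nu} give, for $0\le x\le A$,
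\[
v(x+1)\le\frac Cb\int_{-\infty}^x\sin(b(x-y))\,\nu(y)\,dy\le\frac Cb+C\int_0^x(A-y)e^{-3(A-y)/4}v(y)\,dy .
\]
We already know that $v\le C/b$ on $[-A-1,1]$. By Gronwall's lemma, $v\le C/b$ on $[-A-1,A+1]$.

Consequently $\nu(y)\le Cb^{-1}e^{-3(A-y)/4}$ on $[0,A]$. In view of \eqref{A}, both $\nu(x)$ and the last term of \eqref{contr} tend to $0$ uniformly in $x\in[0,A-\sqrt A]$. By \eqref{contr}, so does $f$. Put $\tilde v:=v-\nu\in[0,v]$. Using also \eqref{nu}, \eqref{v0} and \eqref{err}, we get, uniformly on the same interval,
\[
\tilde v(x)=\frac\alpha b\big(\cos bx+o(1)\big),\qquad \tilde v(-1-x)=\frac\alpha b\big(\cos bx+o(1)\big).
\]

We can now evaluate \eqref{dq}, where $q(x)=e^{a-2aA}\,\tilde v(x)\tilde v(-1-x)$. The intervals $[-\frac12,0]$ and $[A-\sqrt A,A]$ contribute $O(e^{-2aA}b^{-5/2})$. The half-line $[A,\infty)$ contributes at most $\mu\int_A^\infty T=\Lambda(A+1)\le Cb^{-1}e^{-2aA}$. Since $\mu e^a\to1$,
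\[
d_\mu\sim e^{-2aA}\,\frac{\alpha^2}{b^2}\int_0^{\pi/(2b)}\cos^2(bx)\,dx=\frac{\pi\alpha^2}{4b^3}\,e^{-2aA}.
\]
Finally $(1-a)A\to0$, so \eqref{cstar} and \eqref{A} give $\alpha^2e^{-2aA}\sim e^{2c_*-1/3}e^{-\pi/b}$. \hfill$\square$

\section{Estimates on the complete graph}\label{s4}

\subsection{Paths behind a barrier: proofs of Propositions \ref{up} and \ref{low}}\label{s41}

Let $\phi(x):=e^{a(x+1)}\sin(b(x+1))$. It is the imaginary part of $e^{s(x+1)}$, so
\begin{equation}\label{harm}
\phi(x)=\mu\int_0^{x+1}\phi(y)\,dy,\qquad x\ge0 .
\end{equation}
Test functions of this kind go back to Kesten \cite{K}. Paths confined to a strip also play a central role in \cite{D,DG,DSW}.

\begin{proof}[Proof of Proposition \ref{up}]
Let $H:=\pi/b-3$. A path is a \emph{crossing} if its partial gains satisfy $0<S_j<H$ for $1\le j<k$ and $S_k\ge H$, where $k$ is its length. A vertex is \emph{marked} if a crossing starts from it.

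Consider any path $v_0,\dots,v_m$, with partial gains $S_0=0,\dots,S_m$. If $S_j\ge H$ and $S_j>S_i$ for all $i<j$, then reading the path backwards from $v_j$ shows that $v_j$ is marked. Each gain is at most $1$, so there are at least $S_m-H$ such indices $j$. Hence $G_n(\mu)$ is at most $H$ plus the number of marked vertices.

Each gain has density at most $\mu/n$ on $(-\infty,1]$. So the mean number of crossings of length at most $k$ from a given vertex is at most $u_k(0)$, where $u_k=1$ on $[H,H+1]$, $u_0=0$ on $[0,H)$, and
\[
u_{k+1}(x)=\mu\int_0^{x+1}u_k(y)\,dy,\qquad 0\le x<H .
\]
We have $\phi>0$ on $[0,H+1]$ and $\phi\ge e^{aH}\phi(0)$ on $[H,H+1]$. By \eqref{harm} and induction, $u_k\le e^{-aH}\phi/\phi(0)$. A vertex is therefore marked with probability at most $e^{-aH}\le Ce^{-\pi/b}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
We use a population of bounded size, as in the selection models of \cite{BD,BG}. Gains are computed at price $\lambda=\lambda_n$. Let $\kappa:=\eps_n^{3/2}$, and let $b$ and $\phi$ correspond to $\mu:=\lambda(1-\kappa)^5$. By \eqref{taylor}, $\pi/b=\pi/\sqrt{2\eps_n}+O(1)$.

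Let $I:=\{x\in[0,\pi/b-1]:\phi(x)\ge\phi(0)\}$. For large $n$, log-concavity of $\phi$ shows that $I$ contains $[0,\pi/b-1-\kappa]$. Also $\phi\le0$ on $[\pi/b-1,\pi/b]$. So by \eqref{harm},
\begin{equation}\label{sub}
\mu\int_{I\cap[0,x+1]}\phi\ \ge\ \phi(x)-\kappa\phi(0)\ \ge\ (1-\kappa)\phi(x),\qquad x\in I .
\end{equation}
The barrier also gives $\bar\phi:=\max_I\phi\le Ce^{\pi/b}\phi(0)$. Put
\[
Z:=4\kappa^{-2}\bar\phi\log n,\qquad N:=\lceil Z/\phi(0)\rceil,\qquad \ell:=\lfloor\kappa n/N\rfloor .
\]
As $\Theta_n\ge1$, we have $\eps_n\ge(\log n)^{-2}$. Hence $\ell\ge c\,\Theta_n(\log n)^{-10}\ge\pi/b+1$, and in particular $N(\pi/b+1)\le\kappa n$.

We build disjoint sets of vertices $\mathcal Z_0,\dots,\mathcal Z_\ell$. Each has at most $N$ elements, and these carry positions $x_u\in I$ with $\sum_{u\in\mathcal Z_k}\phi(x_u)\ge Z$. Let $\mathcal Z_0$ consist of $N$ fixed vertices at position $0$.

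Suppose that $\mathcal Z_0,\dots,\mathcal Z_k$ are built, with $k<\ell$. At least $(1-\kappa)n$ vertices lie outside these sets, and the edges joining them to $\mathcal Z_k$ have not been examined. For such a vertex $v$, if exactly one $u\in\mathcal Z_k$ satisfies $x_u+g_{uv}\in I$, put $x_v:=x_u+g_{uv}$ and $\xi_v:=\phi(x_v)$. Otherwise put $\xi_v:=0$. Given the past, the $\xi_v$ are independent.

On $[-\pi/b,1]$ the density of a gain is at least $(1-\kappa)\lambda/n$. For a given $u$, the probability that another vertex of $\mathcal Z_k$ also qualifies is at most $N\pi/(bn)\le\kappa$. By \eqref{sub}, the conditional mean $m$ of $\sum_v\xi_v$ therefore satisfies
\[
m\ge(1-\kappa)^4\frac\lambda\mu Z=\frac Z{1-\kappa}.
\]
The conditional second moments of the $\xi_v$ sum to at most $\bar\phi m$. Using $e^{-x}\le1-x+x^2/2$ for $x\ge0$ in Chernoff's bound, we see that $\sum_v\xi_v<(1-\kappa)m$ has conditional probability at most $\exp(-\kappa^2m/(2\bar\phi))\le n^{-2}$. Outside this event, let $\mathcal Z_{k+1}$ be a minimal set on which the $\xi_v$ sum to at least $Z$. It has at most $N$ elements.

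So w.h.p.\ the construction reaches $\mathcal Z_\ell$. Any $v\in\mathcal Z_\ell$ ends a path of length $\ell$ with gain $x_v\ge0$. Thus $L_n(\lambda)\ge\ell\ge\Theta_n(\log n)^{-11}$.
\end{proof}

\subsection{Conditional means and local rules}\label{s42}

The method of this subsection is that of Aldous for the assignment problem \cite{A92,A01}. The \emph{$r$-neighborhood} of a vertex is the weighted ball of radius $r$ around it in the graph of edges of weight at most $r$. That of an edge is the union of those of its endpoints. The $r$-neighborhoods of two fixed vertices of $K_n$ converge jointly, in total variation, to independent copies of the $r$-neighborhood of $o$ in $\T$. Truncation and Chebyshev's inequality give the following standard consequence.

\begin{fact}\label{lln}
Let $f(v)$ be a measurable function of the $r$-neighborhood of $v$, bounded by a constant times one plus the degree of $v$ in this neighborhood. Then $n^{-1}\sum_{v\in K_n}f(v)\to\E[f(o)]$ in probability.
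\end{fact}

Consider an invariant decoration of $\T$. A property which holds a.s.\ at the root holds a.s.\ at every vertex \cite{AL}. Almost surely the weighted tree has no nontrivial automorphism. Let $Q(\T,o)$ be the conditional law of the decoration given the weights. Under $\vec\P$, its conditional law given $(\T,o,u)$ is $Q(\T,o)$, and by invariance it is also $Q(\T,u)$. So a.s.\ $Q$ does not depend on the root.

Fix $B$, and call an edge \emph{light} if its weight is at most $B$. Let $f$ be a bounded function of the decorated tree seen from a vertex, or from an oriented light edge. By the above, its conditional mean $\bar f$ given the weights is one and the same function of the weighted tree at every vertex or edge. For $r\ge B$, let $f^{(r)}$ be the conditional mean of $\bar f$ given the $r$-neighborhood. It is taken under $\P$ for a vertex, and under the finite measure $\vec\P(\cdot\,;w_{ou}\le B)$ for an edge. By martingale convergence,
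\begin{equation}\label{mart}
f^{(r)}\longrightarrow\bar f\quad\text{everywhere on $\T$, almost surely.}
\end{equation}
If $f$ is symmetric or antisymmetric under reversal of the edge, so is $f^{(r)}$. The rule $f^{(r)}$ also makes sense on $K_n$, where we set it to $0$ if the neighborhood is not a tree.

\subsection{Proof of Proposition \ref{dual}}\label{s43}

\noindent{\bf An invariant subgraph.} We attach a message $X_{v\to u}$ to each oriented edge of $\T$, subject to the following rule: $X_{v\to u}=\min(Y,-Y')$, where $Y\ge Y'$ are the two largest of the numbers $g_{vu'}+X_{u'\to v}$ over the neighbors $u'\ne u$ of $v$.

By \eqref{RDE} and Kolmogorov's theorem, the messages directed to the root can be chosen so that, for each $k$, those sent by generation $k$ are independent copies of $X$, independent of the weights up to that generation. The rule then determines all other messages.

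By the Mecke formula, under $\vec\P$ the gain $g_{ou}$ has distribution $\mu\,dg$ on $(-\infty,1]$. Given this gain, the two half-trees, with their messages directed to the edge $ou$, are independent and have the same fixed law. So the messages are invariant, and under $\vec\P$ the pair $(X_{u\to o},X_{o\to u})$ is distributed as $(X,X')$. Let
\[
\cC:=\{uv:\ g_{uv}+X_{u\to v}+X_{v\to u}>0\}.
\]
Label the neighbors $u_1,u_2,\dots$ of $o$ so that the numbers $Y_j=g_{ou_j}+X_{u_j\to o}$ decrease. Then
\begin{equation}\label{out}
X_{o\to u_1}=\min(Y_2,-Y_3),\quad X_{o\to u_2}=\min(Y_1,-Y_3),\quad X_{o\to u_j}=\min(Y_1,-Y_2)\ \ (j\ge3).
\end{equation}
So the edges of $\cC$ at $o$ are $ou_1$ and $ou_2$ if $Y_1+Y_2>0$, and there are none otherwise. Integrating $\frac12$ and $\frac12\mu(1-g)$ against $\mu\,dg$ over $-X-X'<g\le1$, we find that the pair associated with $\cC$ is $(d_\mu,\omega_\mu)$.

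\smallskip
\noindent{\bf A certificate.} For an antisymmetric function $h$ on oriented edges, put
\[
\Phi_v(h):=\frac12\Big(\sup_{u\ne u'}\,(g_{vu}+h_{vu}+g_{vu'}+h_{vu'})\Big)_+ ,
\]
where $u,u'$ are neighbors of $v$. This is a convex function of $h$. Take $h_{vu}:=X_{u\to v}-X_{v\to u}$, and write $\Gamma_j:=g_{ou_j}+h_{ou_j}=Y_j-X_{o\to u_j}$. By \eqref{out}, there are two cases.
\begin{itemize}
\item If $Y_1+Y_2\le0$, then $\Gamma_1=Y_1-Y_2$ and $\Gamma_j=Y_j-Y_1$ for $j\ge2$. So $\Phi_o(h)=0$.
\item If $Y_1+Y_2>0$, then $\Gamma_j\le Y_2+Y_3\le\min(\Gamma_1,\Gamma_2)$ for $j\ge3$, and $\Gamma_1+\Gamma_2\ge(Y_1-Y_2)+(Y_2-Y_1)=0$. So $\Phi_o(h)=\frac12(\Gamma_1+\Gamma_2)$.
\end{itemize}
In both cases $\Phi_o(h)=\frac12\sum_{u:\,ou\in\cC}(g_{ou}+h_{ou})$. The terms in $h$ are integrable by Proposition \ref{exist}, and have mean zero by antisymmetry. Hence
\begin{equation}\label{Phi}
\E[\Phi_o(h)]=d_\mu-\omega_\mu/\mu .
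\end{equation}

\noindent{\bf Passage to $K_n$.} Let $f:=\max(-B,\min(h,B))$ on light edges and $f:=0$ on the others. We have
\[
g_{ou}+|h_{ou}|\le g_{ou}+|X_{u\to o}|+\max(|Y_1|,|Y_3|).
\]
By Proposition \ref{exist}, the right side tends to $-\infty$ along the neighbors of $o$, and the positive part of its supremum is integrable. So $\E[\Phi_o(f)]\to\E[\Phi_o(h)]$ as $B\to\infty$, by dominated convergence.

For fixed $B$, Jensen's inequality gives $\E[\Phi_o(\bar f)]\le\E[\Phi_o(f)]$, and \eqref{mart} gives $\E[\Phi_o(f^{(r)})]\to\E[\Phi_o(\bar f)]$. We can thus choose $B$ and $r$ so that $\E[\Phi_o(f^{(r)})]<\E[\Phi_o(h)]+\eta/\mu$.

In $K_n$, split the gain of each edge $uv$ by giving $\frac12(g_{vu}+f^{(r)}_{vu})$ to $v$ and the rest to $u$. Summing along a path, and treating its two endpoints separately, we obtain
\[
G_n(\mu)\le1+B+\sum_{v\in K_n}\Phi_v(f^{(r)}).
\]
Each term $\Phi_v(f^{(r)})$ is at most $1+B$, and the edges with $g_{vu}<-1-2B$ may be left out of its supremum. So Fact \ref{lln} applies, and \eqref{Phi} concludes the proof. \hfill$\square$

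\subsection{Proof of Proposition \ref{primal}}\label{s44}

We use the description of the matching polytope. To avoid confusion with $K_n$, the vertices and edges of the graph in it are called \emph{nodes} and \emph{links}.

\begin{fact}[Edmonds \cite{E}]\label{edm}
A nonnegative vector $z$ on the links of a finite graph is a convex combination of matchings if and only if
\begin{enumerate}
\item[(a)] its sum over the links at each node is at most $1$;
\item[(b)] for each connected set $S$ of nodes, its sum over the links inside $S$ is at most $\lfloor|S|/2\rfloor$.
\end{enumerate}
\end{fact}

Let $\cC$ be an invariant subgraph associated with $(d,\omega)$. We may assume $d>0$.

\smallskip
\noindent{\bf Step 1: a fractional matching.} We use a Tutte-type reduction to matchings. Each vertex $v$ owns two nodes $v',v''$, and one node $(v,e)$ for each light edge $e\ni v$. The links are $v'v''$, the links $(u,e)(v,e)$ for $e=uv$, and the \emph{active} links $(v,e)v'$ and $(v,e)v''$. For a vector $z$ on the links, put
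\[
\ell(z):=\frac12\sum_{\text{active}}z,\qquad w(z):=\frac12\sum_{\text{active}}w_e\,z,\qquad U(z):=\sum_{\text{nodes}}\Big(1-\sum_{\text{links at the node}}z\Big).
\]
Each of these is a sum of contributions of the vertices.

On $\T$, the subgraph $\cC$ defines a random matching. Use $v'v''$ if $v$ has degree $0$, and use $(u,e)(v,e)$ if $e$ is light and not in $\cC$. If $v$ has degree $2$, assign its two edges to $v',v''$ in uniform random order, and use the corresponding active links for those which are light.

Let $z$ be the conditional mean of this matching given the weights. It satisfies (a) and (b) for all finite sets. Let $\eta_B$ be the mean number of edges of $\cC$ at $o$ which are not light, so that $\eta_B\to0$ as $B\to\infty$. The mean contributions of $o$ to $\ell(z)$, $w(z)$ and $U(z)$ are respectively $d-\eta_B/2$, at most $\omega$, and $\eta_B$.

Let $z^{(r)}$ be the local approximation of $z$ from Section \ref{s42}, and fix an integer $k$. On $\T$ or on $K_n$, call a vertex $v$ \emph{good} if $z^{(r)}/(1+1/k)$ satisfies (a) at the nodes of $v$, and (b) for all connected sets of at most $k$ nodes which contain a node of $v$. These are finitely many conditions. By \eqref{mart}, each vertex of $\T$ is a.s.\ good for all large $r$. Put $\tilde z:=(1+1/k)^{-2}z^{(r)}$ on the links whose nodes are owned by good vertices, and $\tilde z:=0$ elsewhere.

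On $K_n$, the vector $\tilde z$ satisfies (a) with bound $k/(k+1)$, and (b) for $|S|\le k$. For $|S|>k$, its sum inside $S$ is at most $\frac k{k+1}\frac{|S|}2\le\frac{|S|-1}2$. So $\tilde z$ is a convex combination of matchings. Given $\eta>0$, choose $B$, then $k$, then $r$ large. By Fact \ref{lln}, w.h.p.
\begin{equation}\label{frac}
\ell(\tilde z)\ge(d-\eta)n,\qquad w(\tilde z)\le(\omega+\eta)n,\qquad U(\tilde z)\le\eta n .
\end{equation}

\noindent{\bf Step 2: rounding.} W.h.p.\ there are $O(n)$ nodes. By Carath\'eodory's theorem, $(\ell,w,U)(\tilde z)$ is a convex combination of the values at four matchings. We merge them two at a time, in the manner of \cite{AFK}.

Take matchings $M_0,M_1$ and $t\in[0,1]$. Their symmetric difference consists of disjoint paths and cycles. Delete $O(\sqrt n)$ of its links so that each component has at most $\sqrt n$ links. In each component, independently, keep the links of $M_1$ with probability $t$ and those of $M_0$ otherwise. Keep also $M_0\cap M_1$. The result is a matching. Each of $\ell,w,U$ has variance $O(n^{3/2})$ on it, and mean within $O(\sqrt n)$ of the value at $(1-t)M_0+tM_1$. After three such operations we find a matching $M$ which satisfies \eqref{frac} up to errors $o(n)$.

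Let $\mathcal H$ be the set of light edges both of whose nodes are covered by active links of $M$. It has maximal degree at most $2$ and weight at most $w(M)$. If just one node of an edge is covered by an active link, its other node is unmatched. As $U(M)$ counts the unmatched nodes, $\mathcal H$ has at least $\ell(M)-U(M)$ edges. If $v$ has degree $1$ in $\mathcal H$, then one of $v',v''$ is unmatched or is matched to a node of such a half-used edge. So there are at most $U(M)$ vertices of degree $1$.

The mean number of light cycles of each fixed length is bounded, so w.h.p.\ $\mathcal H$ has $o(n)$ cycles. We delete one edge from each. We have shown:
\begin{quote}
$(*)$ For every $\eta>0$, w.h.p.\ there are at most $\eta n$ disjoint paths which cover at least $(d-3\eta)n$ vertices and have total weight at most $(\omega+2\eta)n$.
\end{quote}

\noindent{\bf Step 3: joining the paths.} Short paths are also joined into a long one in \cite{D,DG}. Here simple sprinkling is enough. Fix $\theta\in(0,d/8)$ and a large integer $j$. Write $w_e=\min(w'_e/(1-\theta),\,w''_e/\theta)$, with $w',w''$ independent copies of the weights. Apply $(*)$ to $w'$ with $\eta=\theta/j$. Cut the paths into $N$ oriented segments of exactly $j$ vertices and discard the remainders. Then $(d-4\theta)n\le Nj\le n$.

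Draw an arc from a segment $P$ to another segment $P'$ if an edge with $w''_e\le\theta$ joins one of the last $\lfloor\theta j\rfloor$ vertices of $P$ to one of the first $\lfloor\theta j\rfloor$ vertices of $P'$. Given $w'$, the arcs are independent, with a probability $p$ such that $Np\ge cd\theta^3j$. For large $j$ we have $4^Ne^{-p\theta^2N^2}\to0$. So w.h.p.\ every set of at least $\theta N$ segments sends an arc to every disjoint set of at least $\theta N$ segments.

Following \cite{BKS}, run a depth-first search until the finished and the unvisited segments are equally numerous. No arc goes from the former to the latter, so the stack is a directed path through at least $(1-2\theta)N$ segments. It yields a path in $K_n$ with at least $(1-2\theta)^2(d-4\theta)n$ vertices. Each joining edge has weight at most $1$, so the total weight is at most $(\omega+2\theta)n/(1-\theta)+n/j$. It remains to take $\theta$ small and then $j$ large. \hfill$\square$

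\appendix
\section{Appendix}

\subsection{Existence of solutions: proof of Proposition \ref{exist}}

For $B>0$, replace the right side of \eqref{RDE} by its projection on $[-B,B]$. This defines a weakly continuous map of the laws on $[-B,B]$. It has a fixed point by the Schauder--Tychonoff theorem. For this fixed point, the formulas \eqref{Teq} and \eqref{Tbd} for $T$ hold on $[-B,B)$, and $T=0$ on $[B,\infty)$. So Lemma \ref{basic}(i) and (ii) hold inside $(-B,B)$. We prove bounds which are uniform in large $B$.

\emph{Lower bound.} Choose $\eta>0$ with $\mu e^{-\eta}>1/e$. Then $\theta_k\to\infty$ in Lemma \ref{basic}(ii), and we fix an integer $R\ge1$ with $e^{\theta_R/2}>2e^\eta/\mu$. If $\Lambda(-R)\le\eta$, then (ii) on $[-R,R]$ gives $\Lambda(0)\ge e^{\theta_R/2}\Lambda(\frac12)$, which contradicts (i). Hence $\Lambda(-R)>\eta$.

\emph{Upper bound.} Suppose that $e\mu e^{-\Lambda(0)}\le\frac12$, and let $m:=\max_{x\ge0}e^x\Lambda(x)<\infty$. For $x\ge1$,
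\[
\Lambda(x)\le\mu e^{-\Lambda(0)}\int_{x-1}^\infty\Lambda\le\frac m2e^{-x}.
\]
So $m$ is attained in $[0,1]$. It follows that $m\le e\Lambda(0)$ and $\Lambda(1)\le\Lambda(0)/2$, and the Lipschitz bound gives $\Lambda(0)\le2\mu$. In all cases $\Lambda(0)\le\max(2\mu,\log(2e\mu))$.

\emph{Tails.} The two bounds and \eqref{Tbd} give $T(-R)\ge c$. Hence $\Lambda(-x)\ge c\mu(x-R)$ for $x\ge0$, and \eqref{Teq} yields
\[
T(x)\le\Lambda(0)e^{-\Lambda(-x)}\le Ce^{-c\mu x},\qquad 1-T(-x)\le e^{-\Lambda(-x)}+\Lambda(x)\le Ce^{-c\mu x}.
\]
So the fixed points are tight and uniformly integrable as $B\to\infty$. Any limit point satisfies \eqref{Teq} and is a solution. For an arbitrary solution we have $T(0)>0$ by Lemma \ref{basic}(i), and the same computation gives exponential tails. \hfill$\square$

\subsection{Uniqueness in Lemma \ref{wave}}

Let $\Lambda_1,\Lambda_2$ have the stated properties, possibly with different limits. Both are positive, nonincreasing and Lipschitz, and
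\[
\Lambda_i(x)=e^{-1}\int_{x-1}^\infty\big(1-e^{-\Lambda_i(y)}\big)\,dy .
\]
The function $u(x):=e^x|\Lambda_1(x)-\Lambda_2(x)|$ is bounded. Put $\vartheta:=e^{-\min(\Lambda_1,\Lambda_2)}$. Let $(S_k)$ be the random walk of the many-to-one formula, whose steps are standard exponential variables minus $1$. Then
\[
u(x)\le\E\big[\vartheta(x+S_1)\,u(x+S_1)\big],\qquad\text{hence}\qquad u(x)\le\|u\|_\infty\,\E\Big[\prod_{j=1}^k\vartheta(x+S_j)\Big].
\]
The walk is centered, so $x+S_j\le0$ infinitely often. On $(-\infty,0]$ we have $\vartheta\le\vartheta(0)<1$. Letting $k\to\infty$ gives $u=0$. \hfill$\square$

\end{document}
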